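# The sharp flatness threshold for the F. and M. Riesz theorem in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Azzam, Mourgoglou and Tolsa constructed Reifenberg flat domains in $\mathbb R^{d+1}$, $d\ge2$, with locally finite surface measure, whose harmonic measure is not absolutely continuous. We construct such domains whose flatness $\theta(r)$ tends to zero with the scale $r$, and we find the critical exponent. For boundaries of finite area, the condition $\int_0^1\theta(r)^p\,dr/r<\infty$ forces absolute continuity if and only if $p\le4$. The condition $\theta(r)=O((\log\frac1r)^{-\gamma})$ forces it if and only if $\gamma\ge\frac14$. We also show that an arbitrarily slow failure of Ahlfors regularity can destroy absolute continuity.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb R^{d+1}$ be a bounded domain, with harmonic measure $\omega$ and surface measure $\sigma=\mathcal H^d|_{\partial\Omega}$. For $\xi\in\partial\Omega$ and $r>0$, let $\theta(\xi,r)$ be the least $\theta\in[0,1]$ for which there is a unit vector $e=e(\xi,r)$ such that, inside the open ball $B(\xi,r)$,
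$$\{(x-\xi)\cdot e>\theta r\}\subset\Omega\subset\{(x-\xi)\cdot e\ge-\theta r\}.$$
Put $\theta_\Omega(r)=\sup_\xi\theta(\xi,r)$. If $\theta_\Omega\le\delta/2$ on $(0,r_0]$, then $\Omega$ is $(\delta,r_0)$-Reifenberg flat in the sense of [AMT]. The function $r\theta(\xi,r)$ is nondecreasing in $r$, so each integral condition below implies that the flatness tends to $0$.

### Previous results

The F. and M. Riesz theorem says that $\omega$ and $\sigma$ are mutually absolutely continuous for a rectifiable Jordan curve. The main results in higher dimensions are as follows.

* David and Jerison [DJ], and Semmes [S], proved mutual absolute continuity for NTA domains with Ahlfors regular boundary. Local versions are in [Az, AAM].
* Sufficiently flat Reifenberg domains are NTA [KT]. If $\int_0^1\theta_\Omega^2\,dr/r<\infty$, the boundary has local bi-Lipschitz parametrizations [T, DT], so [DJ] applies.
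* Badger [B] proved $\sigma\ll\omega$ for NTA domains with locally finite $\sigma$, and conjectured that also $\omega\ll\sigma$.
* Azzam, Mourgoglou and Tolsa [AMT] disproved this. For each fixed small $\delta>0$ they found a $(\delta,r_0)$-Reifenberg flat domain with locally finite $\sigma$ and a set $E$ with $\omega(E)>0=\sigma(E)$. Akman [Ak] proved a $p$-harmonic analogue.

The method of [AMT] needs $\omega(B(\xi,r))\ge r^{d-\alpha}$ on $E$ for some $\alpha>0$. This is impossible when $\theta_\Omega(r)\to0$, since then $\omega(B(\xi,r))=r^{d+o(1)}$ by [KT]. To my knowledge, no counterexample with $\theta_\Omega(r)\to0$ was known, and $2$ was the largest Dini exponent known to imply absolute continuity.

### New results

**Theorem 1.** Let $d\ge2$, $\delta,\varepsilon\in(0,\frac12)$ and $r_0>0$. There are a $(\delta,r_0)$-Reifenberg flat domain $\Omega\subset\mathbb R^{d+1}$, with $B(0,(1-\varepsilon)R)\subset\Omega\subset B(0,(1+\varepsilon)R)$ for some $R>0$, and a compact set $E\subset\partial\Omega$, such that:

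* **(a)** $\mathcal H^d(\partial\Omega)<\infty$, and $\partial\Omega\setminus E$ is a $C^\infty$ hypersurface;
* **(b)** $\mathcal H^d(E)=0$ and $\omega(E)\ge1-\varepsilon$, where $\omega$ has its pole at $0$;
* **(c)** $\int_0^1\theta_\Omega(r)^p\,\frac{dr}r<\infty$ for every $p>4$. In particular $\theta_\Omega(r)\to0$.

In addition, either one of the following can be arranged as $r\to0$:

* **(d)** $\theta_\Omega(r)=O\big((\log\frac1r)^{-1/4}(\log\log\frac1r)^{1/2}\big)$;
* **(d′)** $\sup_{\xi\in\partial\Omega}\sigma(B(\xi,r))=O(r^d\psi(r))$, where $\psi$ is any prescribed function with $\psi(r)\to\infty$ as $r\to0$.

One cannot have $\omega(E)=1$, by [B], or bounded $\psi$, by [DJ]. The exponents $4$ and $\frac14$ are also optimal, by the next theorem, which is pointwise and needs no NTA hypothesis.

**Theorem 2.** Let $\Omega\subset\mathbb R^{d+1}$ be any bounded domain. Let $\mathcal G$ be the set of $\xi\in\partial\Omega$ that satisfy at least one of
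$$\text{(D)}\quad\int_0^1\theta(\xi,r)^4\,\frac{dr}r<\infty,\qquad\qquad\text{(L)}\quad\theta(\xi,r)=O\big((\log\tfrac1r)^{-1/4}\big)\ \text{ as }r\to0.$$
Then for $\omega$-almost every $\xi\in\mathcal G$,
$$\liminf_{r\to0}\frac{\omega(B(\xi,r))}{r^d}<\infty\qquad\text{and}\qquad\limsup_{r\to0}\frac{\omega(B(\xi,r))}{r^d}>0.$$
If $\mathcal H^d(\partial\Omega)<\infty$, then $\omega|_{\mathcal G}\ll\sigma$.

**Corollary 3.** Consider bounded domains in $\mathbb R^{d+1}$, $d\ge2$, with $\mathcal H^d(\partial\Omega)<\infty$, and let $p,\gamma>0$.

1. The condition $\int_0^1\theta_\Omega^p\,dr/r<\infty$ implies $\omega\ll\sigma\ll\omega$ if and only if $p\le4$.
2. The condition $\theta_\Omega(r)=O((\log\frac1r)^{-\gamma})$ implies $\omega\ll\sigma\ll\omega$ if and only if $\gamma\ge\frac14$.

Indeed, $\sigma\ll\omega$ holds in all these cases by [KT] and [B], and Theorems 1 and 2 decide the other direction.

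### Ideas and their sources

The following heuristic explains the exponent. A wrinkle of slope $a$ changes the logarithm of the Poisson kernel by an amount with $\omega$-variance of order $a^2$ and $\omega$-mean of order $a^3$. For a sequence of wrinkles, the drift can overcome the fluctuations only if $\sum(a_j^3)^2/a_j^2=\sum a_j^4$ diverges.

The cubic drift is Wolff's discovery [W]; see also [LVV]. Making the area finite by removing the roughness where harmonic measure has low density is the idea of [AMT]. The use of $\log|\nabla u|$, for the Green function $u$, follows the planar theory [JW]. Our proof of Theorem 2 replaces its harmonicity by an identity built from the classical divergence structure of the higher mean curvatures (cf. [R]). Curvature of level sets is also used in [BJ] to bound the dimension of harmonic measure, and points of zero density are studied in [LT].

The proofs of both theorems use only standard potential theory, measure theory and elliptic estimates. Sections 2 and 3 are independent, and their notation is local.

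## 2. Proof of Theorem 1

In this section $c$, $C$ and implied constants depend only on $d$.

### 2.1. A periodic model

Take unit vectors $v_1,v_2,v_3\in\mathbb R^2\subset\mathbb R^d$ with sum zero, and put $\varphi(y)=\sum_i\cos(v_i\cdot y)$. This function is periodic under a lattice in $\mathbb R^d$. Write $\langle\cdot\rangle$ for the mean over a period cell. Direct computation and $\Delta\varphi=-\varphi$ give
$$\langle\varphi\rangle=0,\qquad\langle|\nabla\varphi|^2\rangle=\langle\varphi^2\rangle,\qquad\langle\varphi^3\rangle=\tfrac32,\qquad\langle\varphi|\nabla\varphi|^2\rangle=\tfrac12\langle\varphi^3\rangle=\tfrac34 .$$

The function $U_b(y,t)=t-be^{-t}\varphi(y)$ is harmonic. For small $b$, its zero set in $\{t\ge-1\}$ is the graph of the function $g=g_b$ determined by $ge^g=b\varphi$. Thus $g_b(y)$ is smooth in $(b,y)$, and in every $C^k$ norm
$$g_b=b\varphi-b^2\varphi^2+\tfrac32b^3\varphi^3+O(b^4).$$
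On this graph $\nabla U_b=(1+g)(-\nabla g,1)$. So the length of the gradient, and its flux density with respect to $dy$, are
$$\mu_b=(1+g)(1+|\nabla g|^2)^{1/2},\qquad m_b=(1+g)(1+|\nabla g|^2).$$

**Lemma 4.** There is $b_0>0$ such that for $0\le b\le b_0$ and $0\le s\le1$,
$$\langle m_b\,\mu_b^{-s}\rangle\le1-\tfrac1{10}sb^3+Cs^2b^2 .$$

*Proof.* The divergence theorem gives $\langle m_b\rangle=\langle\partial_tU_b(\cdot,1)\rangle=1$. Up to $O(b^4)$,
$$\begin{aligned}m_b\log\mu_b&=g+\tfrac12g^2-\tfrac16g^3+\tfrac12|\nabla g|^2+\tfrac32g|\nabla g|^2\\&=b\varphi+\tfrac12b^2(|\nabla\varphi|^2-\varphi^2)+b^3\big(\tfrac13\varphi^3-\tfrac12\varphi|\nabla\varphi|^2\big).\end{aligned}$$
Hence $\langle m_b\log\mu_b\rangle=b^3/8+O(b^4)$. Finally, $\mu_b^{-s}=1-s\log\mu_b+O(s^2b^2)$. ∎

### 2.2. The domains

We shall choose, in this order, a constant $A=A(d)\ge1$, an integer $J$ that is large in terms of $d,A,\delta,\varepsilon$, and a number $K>0$. For $j\ge J$ put
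$$s_j=\Big(\frac{\log j}j\Big)^{1/4},\qquad a_j=As_j .$$
Let $(r_j)$ be **any** sequence with
$$r_J=1,\qquad 0<r_{j+1}\le j^{-8}r_j,$$
and put $\ell_j=j^{-4}r_j$. Then $r_{j+1}\le j^{-4}\ell_j$. The choices of $A,J,K$ will not depend on $(r_j)$.

We construct smooth bounded domains $\Omega_j$, starting from $\Omega_J=B(0,1/a_J)$. Let $\Sigma_j=\partial\Omega_j$. Let $u_j$ be the Green function with pole $0$, extended by zero. Put $k_j=|\nabla u_j|$ on $\Sigma_j$, so that harmonic measure is $\omega_j=k_j\mathcal H^d|_{\Sigma_j}$. Finally, put $X_j=\log(Kk_j)$.

We maintain the following property, with $C_0=C_0(d)$.

**(R$_j$)** Let $\xi\in\Sigma_j$. Take orthonormal coordinates $(y,t)$ centred at $\xi$, with the $t$-axis along the inner normal. In $B(\xi,r_j)$, the domain $\Omega_j$ is $\{t>G(y)\}$, where $G$ is smooth on $\{|y|<r_j\}$ and
$$G(0)=0,\qquad\nabla G(0)=0,\qquad r_j|D^2G|+r_j^2|D^3G|\le C_0a_j .$$

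This holds for $j=J$. We take $J$ so large that $a_J\le b_0$ and $C_0a_J\le1/100$.

Given $\Omega_j$, choose a maximal $10\ell_j$-separated set $Z_j\subset\Sigma_j$. Assigning each point to a nearest point of $Z_j$ partitions $\Sigma_j$ into Borel cells $Q_z$ with
$$\Sigma_j\cap B(z,5\ell_j)\subset Q_z\subset B(z,10\ell_j).$$
Call $z\in Z_j$ *active* if $X_j(z)\ge1/s_j$.

Fix $\chi\in C_c^\infty(\{|y|<1\})$ with $0\le\chi\le1$ and $\chi=1$ for $|y|\le\frac12$. In the coordinates at $z$, put $b(y)=a_j\chi(y/\ell_j)$ if $z$ is active, and $b(y)=0$ otherwise. Replace $G$ near $z$ by
$$\widetilde G(y)=G(y)+r_{j+1}\,g_{b(y)}(y/r_{j+1}).$$
These changes take place in the disjoint balls $B(z,2\ell_j)$, and they define $\Omega_{j+1}$. They also define a diffeomorphism $T_j:\Sigma_j\to\Sigma_{j+1}$, given on $Q_z$ by $(y,G(y))\mapsto(y,\widetilde G(y))$. It moves points by at most $Ca_jr_{j+1}$.

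If $\xi\in Q_z$, then $\Omega_{j+1}=\{t>\widetilde G\}$ in $B(\xi,3\ell_j)$. For $|y|\le20\ell_j$ we have $|\nabla G|\le Cj^{-4}$ and
$$|\nabla\widetilde G|+r_{j+1}|D^2\widetilde G|+r_{j+1}^2|D^3\widetilde G|\le C(a_j+j^{-4})\le Ca_{j+1}.$$
Here $C$ does not depend on $C_0$, since only $C_0a_j\le1$ was used. Rotating the axes through an angle $O(a_j)$ gives (R$_{j+1}$), provided $C_0$ is large enough.

**The limit domain.** The sets $\{x:\operatorname{dist}(x,\Omega_j^c)>r_{j+1}\}$ increase with $j$. They are connected, because $\Sigma_j$ has a tubular neighbourhood of width $cr_j$. Let $\Omega=\Omega_\infty$ be their union. Summing the displacements shows that for $j<m\le\infty$,
$$\Omega_m\triangle\Omega_j\ \text{ lies within distance }Ca_jr_{j+1}\text{ of }\Sigma_j. \tag{1}$$
Together with (R$_j$), this gives
$$\theta_{\Omega_m}(s)\le Ca_j\Big(\frac s{r_j}+\frac{r_{j+1}}s\Big)\qquad\text{for }\frac{r_{j+1}}2<s\le\frac{r_j}2. \tag{2}$$
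For finite $m$ we also have $\theta_{\Omega_m}(s)\le Ca_m$ when $s\le r_m/2$. Thus $\theta_{\Omega_m}\le Ca_J$ on $(0,\frac12]$ for all $m\le\infty$.

It follows that every ball $B(\xi,s)$ centred on $\partial\Omega_m$ contains a ball of radius $s/4$ disjoint from $\Omega_m$. For $s>\frac12$ this comes from (1) with $j=J$. The same property passes to $\Omega_j\cap\Omega_{j+1}$. For any of these open sets $O$, the usual iteration of the maximum principle gives $\alpha=\alpha(d)\in(0,1)$ with
$$\omega_O^x(\partial O\setminus B(x,s))\le C\big(\operatorname{dist}(x,\partial O)/s\big)^\alpha\qquad(x\in O,\ s>0). \tag{3}$$

In particular, $\omega_m\to\omega$ weakly. To see this, let $f$ be bounded and Lipschitz on $\mathbb R^{d+1}$, and let $h_m$ solve the Dirichlet problem in $\Omega_m$ with data $f$. By (3), $|h_m-f|\le C_f\operatorname{dist}(\cdot,\partial\Omega_m)^{\alpha/2}$. So $h_m-h_\infty\to0$ uniformly on $\partial(\Omega_m\cap\Omega)$, and hence at $0$.

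### 2.3. The effect of one step on the Poisson kernel

By (R$_j$), the Carleson estimate, the Hopf barrier and the boundary Schauder estimate, for $\xi\in\Sigma_j$ we have
$$u_j+r_j|\nabla u_j|+r_j^2|D^2u_j|\le Cr_jk_j(\xi)\quad\text{in }\Omega_j\cap B(\xi,r_j/2). \tag{4}$$
Thus the tangential gradient of $X_j$ is at most $C/r_j$. In particular $X_j=X_j(z)+O(j^{-4})$ on $Q_z$.

**Lemma 5.** For $z\in Z_j$ and $\xi=(y,G(y))\in Q_z$,
$$k_{j+1}(T_j\xi)=k_j(z)\big(\mu_{b(y)}(y/r_{j+1})+O(j^{-2})\big). \tag{5}$$
In particular $\frac12\le k_{j+1}(T_j\xi)/k_j(\xi)\le2$. Moreover,
$$\|u_{j+1}-u_j\|_\infty\le Cr_{j+1}\max k_j. \tag{6}$$

*Proof.* We use induction on $j$, and write $r=r_{j+1}$.

*Step 1: slow variation.* We claim that
$$k_j(\xi')\le Ck_j(\xi)\big(1+|\xi-\xi'|/r_j\big)^{\alpha/2}\qquad(\xi,\xi'\in\Sigma_j). \tag{7}$$
Let $i\in[J,j]$ be the largest index with $|\xi-\xi'|\le r_i/4$, or let $i=J$ if there is none. The function $k_i$ has comparable values at the preimages of $\xi$ and $\xi'$ in $\Sigma_i$. This follows from (4) in the first case, and from the constancy of $k_J$ in the second.

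By induction, $k_j(\xi')\le C4^{j-i}k_j(\xi)$. If $i<j$, then $|\xi-\xi'|/r_j\ge J^{8(j-i-1)}/4$. So (7) holds once $J^{4\alpha}\ge4$.

*Step 2: comparison of the Green functions.* The function $w=u_{j+1}-u_j$ is continuous on $\mathbb R^{d+1}$ and harmonic in $O=\Omega_j\cap\Omega_{j+1}$. Put
$$N=\sup\{|w(x)|/k_j(\xi):\ \xi\in\Sigma_j,\ |x-\xi|\le r\}<\infty .$$
Outside $O$, the function $w$ vanishes except within distance $r$ of $\Sigma_j$. Hence (7) gives, for every $\xi\in\Sigma_j$,
$$|w(x)|\le CNk_j(\xi)(1+|x-\xi|/r_j)^{\alpha/2}\qquad(x\notin O).$$
Integrate this against harmonic measure of $O$, using (3) on dyadic annuli. Since $\sum_n2^{-n\alpha/2}<\infty$, we get
$$|w|\le CNk_j(\xi)\quad\text{in }B(\xi,r_j). \tag{8}$$

By (4) and (8), $u_{j+1}\le C(r_j+N)k_j(\xi)$ in $B(\xi,r_j/2)$. There is a ball $B'$ of radius $r_j/10$, at distance $r$ from $\xi$, which is disjoint from $\Omega_{j+1}$. Comparing the subharmonic function $u_{j+1}$ with a radial harmonic function in $2B'\setminus B'$ gives
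$$u_{j+1}\le C\frac r{r_j}(r_j+N)k_j(\xi)\quad\text{in }\overline B(\xi,r).$$
Also $u_j\le Crk_j(\xi)$ there. Thus $N\le Cr+Cj^{-8}N$, and so $N\le Cr$. The maximum principle now gives (6).

*Step 3: comparison with the model.* Fix $\xi=(y,G(y))\in Q_z$. Put $b=b(y)$, $y_0=y/r$ and $L=j^2$. In the coordinates at $z$, define
$$v(y',t')=\frac{u_{j+1}(ry',G(y)+rt')}{r\,k_j(z)},\qquad\gamma(y')=\frac{\widetilde G(ry')-G(y)}r .$$
Since $Lr\le j^{-2}\ell_j$, the function $v$ is harmonic in
$$\mathcal D=\{|y'-y_0|<L,\ \gamma(y')<t'<L\}$$
and vanishes on the graph of $\gamma$. The bounds $|\nabla G|\le Cj^{-4}$ and $r/\ell_j\le j^{-4}$, together with (R$_j$), give
$$\|\gamma-g_b\|_{C^3(\{|y'-y_0|\le L\})}\le Cj^{-2},\qquad\gamma(y_0)=g_b(y_0).$$
So the boundary values of $v-U_b$ on the graph of $\gamma$ have $C^3$ norm $O(j^{-2})$.

By (4), $\partial_tu_j=k_j(z)(1+O(j^{-4}))$ in $\Omega_j\cap B(z,20\ell_j)$. Integrating in $t$ and using (8) with $N\le Cr$, we get $v=(t')^++O(1)$ in $\mathcal D$. Hence $|v-U_b|\le C$ in $\mathcal D$. The harmonic function
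$$H=\frac{|y'-y_0|^2-d(t'+1)^2}{L^2}+\frac{(2d+1)(t'+1)}L$$
is nonnegative on $\mathcal D$, and is at least $1$ on its top and sides. Therefore $|v-U_b|\le C(j^{-2}+H)$.

Within distance $1$ of $(y_0,\gamma(y_0))$, this bound is $O(j^{-2})$. The boundary Schauder estimate gives $|\nabla v-\nabla U_b|\le Cj^{-2}$ at that point, which proves (5). ∎

### 2.4. Most of the harmonic measure stays active

Put $\Psi_j(x)=\min(1,e^{1-s_jx})$ and $I_j=\int\Psi_j(X_j)\,d\omega_j$.

**Lemma 6.** If $A=A(d)$ is large enough and $J$ is large, then $I_{j+1}\le I_j+Cj^{-2}$.

*Proof.* Fix $z\in Z_j$ and let $x=X_j(z)$. Since $\Psi_j$ is $1$-Lipschitz, it suffices to prove
$$\int_{T_jQ_z}\Psi_{j+1}(X_{j+1})\,d\omega_{j+1}\le\big(\Psi_j(x)+Cj^{-2}\big)\,\omega_j(Q_z). \tag{9}$$
Write $r=r_{j+1}$, $\ell=\ell_j$ and $s=s_{j+1}$. Note that $(1-1/j)s_j\le s\le s_j$. Let $Q'$ be the projection of $Q_z$ to the $y$-plane. It contains $\{|y|\le2\ell\}$, and $|Q'|\le C\ell^d$. In the coordinate $y\in Q'$, estimates (4) and (5) give
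$$d\omega_j=k_j(z)(1+O(j^{-4}))\,dy,\qquad d\omega_{j+1}=k_j(z)\,m_{b(y)}(y/r)\,(1+O(j^{-2}))\,dy .$$
If $z$ is inactive, then $b=0$ and $\Psi_j(x)=1$, so (9) follows.

Suppose that $z$ is active. Put
$$f(y,y')=m_{b(y)}(y')\,\mu_{b(y)}(y')^{-s}-1 .$$
This function is periodic in $y'$, vanishes for $|y|\ge\ell$, and satisfies $|\nabla_yf|\le C/\ell$. Freeze the first variable on each period cell of size $r$, and apply Lemma 4:
$$\int f(y,y/r)\,dy=\int\langle f(y,\cdot)\rangle\,dy+O(r\ell^{d-1})\le\ell^d\Big((CA^2-cA^3)\frac{\log j}j+Cj^{-4}\Big).$$
Fix $A$ so large that the right side is at most $-5|Q'|(\log j)/j$. Using $\Psi_{j+1}(X)\le e^{1-sX}$ and (5), we bound the left side of (9) by
$$e^{1-sx}(1+Cj^{-2})\Big(1-\frac{5\log j}j\Big)\omega_j(Q_z)\le\exp\Big(1-\big(1-\tfrac1j\big)s_jx-\frac{3\log j}j\Big)\,\omega_j(Q_z).$$
If $s_jx\le3\log j$, the last exponential is at most $e^{1-s_jx}=\Psi_j(x)$. Otherwise it is at most $ej^{-2}$. This proves (9). ∎

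Thus $I_j\le I_J+C/J$. Take $J$ with $C/J\le\varepsilon/4$, and then $K$ so large that $I_J\le\varepsilon/4$. On inactive cells $\Psi_j(X_j)\ge\frac12$. Therefore
$$\omega_j(E_j)\ge1-\varepsilon,\qquad\text{where }E_j=\bigcup_{z\in Z_j\text{ active}}\overline B(z,20\ell_j).$$

These sets decrease. Indeed, if $z\in Z_j$ is inactive, then (5) gives
$$X_{j+1}<1/s_j+Cj^{-2}<1/s_{j+1}\quad\text{on }T_jQ_z,$$
because $1/s_{j+1}-1/s_j\ge1/j$ for large $j$. So every active point of $Z_{j+1}$ lies in $T_jQ_z$ for an active $z$, and $E_{j+1}\subset E_j$.

Put $E=\partial\Omega\cap\bigcap_jE_j$. By weak convergence,
$$\omega(E_j)\ge\limsup_m\omega_m(E_j)\ge\limsup_m\omega_m(E_m)\ge1-\varepsilon.$$
Hence $\omega(E)\ge1-\varepsilon$. The domains $\Omega$ and $\Omega_j$ coincide outside $E_j$, so $\partial\Omega\setminus E$ is smooth.

### 2.5. Surface measure

Now let $C'$ denote constants that may depend on $d,J,K$, but not on $(r_j)$. If $z\in Z_m$ is active, then $k_m\ge cK^{-1}e^{1/s_m}$ on $Q_z$, so
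$$\ell_m^d\le C'e^{-1/s_m}\,\omega_m(Q_z). \tag{10}$$
Summing over the active $z$ and letting $m\to\infty$ gives $\mathcal H^d(E)=0$.

Let $x\in\partial\Omega$ and $r_j\le s\le1$. By Lemma 5, $2^{-i}/C'\le k_i\le C'2^i$ for all $i$. Apply the maximum principle to the gradient of $u_j$ minus the fundamental solution. It gives $|\nabla u_j|\le C'2^j$ in $\Omega_j\setminus B(0,1)$. By (1) and (6), for finite $m\ge j$,
$$\sup_{B(x,4s)}u_m\le C'2^js+C'\sum_{i\ge j}2^ir_{i+1}\le C'2^js .$$
Testing $\Delta u_m=\omega_m$ against a cutoff function in this ball, we obtain
$$\omega_m(B(x,2s))\le C'2^js^d. \tag{11}$$
With $m=j$ and the lower bound for $k_j$, this gives $\mathcal H^d(\Sigma_j\cap B(x,s))\le C'4^js^d$.

Next,
$$\partial\Omega\setminus E\subset\Sigma_j\cup\bigcup_{m\ge j}\ \bigcup_{z\in Z_m\text{ active}}T_mQ_z .$$
Each $T_mQ_z$ has area at most $C\ell_m^d$. If it meets $B(x,s)$, then $Q_z\subset B(x,2s)$. Since $\sum_me^{-1/s_m}<\infty$, estimates (10) and (11) give
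$$\sigma(B(x,s))\le C'4^js^d\qquad(x\in\partial\Omega,\ r_j\le s\le1). \tag{12}$$
In particular $\mathcal H^d(\partial\Omega)<\infty$. This completes the proof of (a) and (b).

### 2.6. Choice of scales

By (2), $\int_0^{1/2}\theta_\Omega(s)^p\,ds/s\le C_p\sum_ja_j^p$, which is finite for $p>4$. This proves (c) for every admissible sequence $(r_j)$.

For (d), take $r_{j+1}=j^{-8}r_j$. Suppose $r_{j+1}/2<s\le r_j/2$ with $s$ small, and let $L=\log(1/s)$. Then $L\le9j\log j$, so $j\ge cL/\log L$. Hence
$$\theta_\Omega(s)\le Ca_j\le CL^{-1/4}(\log L)^{1/2}.$$

For (d′), choose the $r_j$ so small that $\psi\ge4^j$ on $(0,r_j]$ for all $j>J$. For $r_{j+1}\le s\le r_j$, estimate (12) then gives $\sigma(B(x,s))\le4C'\psi(s)s^d$.

Finally, for large $J$ we have $\theta_\Omega\le Ca_J\le\delta/2$ on $(0,\frac12]$. Also, (1) places $\Omega$ between the balls $B(0,(1\pm\varepsilon)/a_J)$. Dilating by $2r_0$ finishes the proof; for (d′), run the construction with $\psi(2r_0\,\cdot)$. ∎

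## 3. Proof of Theorem 2

### 3.1. A divergence identity

Let $u$ be positive and harmonic, with $\nabla u\ne0$, on an open set. Put
$$X=\log|\nabla u|,\qquad\nu=\frac{\nabla u}{|\nabla u|},\qquad\rho=\frac u{|\nabla u|},\qquad\kappa=\rho\,\frac{|D^2u|}{|\nabla u|},$$
where $|D^2u|$ is the Hilbert–Schmidt norm. Let $N=(\partial_j\nu_i)_{ij}$. Define functions $H_m$ and vector fields $Y_m$ by the polynomial identities
$$\det(I+sN)=\sum_ms^mH_m,\qquad\operatorname{adj}(I+sN)\,\nu=\sum_ms^mY_m .$$
Then $|H_m|+|Y_m|\le C(\kappa/\rho)^m$.

By Piola's identity for the map $x\mapsto x+s\nu(x)$, the columns of $\operatorname{adj}(I+sN)$ are divergence free. Hence
$$\operatorname{div}\big(\operatorname{adj}(I+sN)\nu\big)=\operatorname{tr}\big(\operatorname{adj}(I+sN)N\big)=\partial_s\det(I+sN).$$
Also $\nu^TN=0$, so $\nu^T\operatorname{adj}(I+sN)=\det(I+sN)\,\nu^T$. Comparing coefficients gives
$$\operatorname{div}Y_m=(m+1)H_{m+1},\qquad\nu\cdot Y_m=H_m .$$

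Since $u$ is harmonic, $H_1=-\nu\cdot\nabla X$. Moreover $N\nu=\nabla X-(\nu\cdot\nabla X)\nu$, so $Y_1=H_1\nu-N\nu=-\nabla X$. Thus $\Delta X=-2H_2$. Direct differentiation gives $\Delta X=\kappa^2\rho^{-2}-2|\nabla X|^2$, and therefore
$$\kappa^2=2\rho^2(|\nabla X|^2-H_2). \tag{13}$$

Because $u\rho^{m-1}=u^me^{-(m-1)X}$, we have
$$\operatorname{div}(u\rho^{m-1}Y_m)=mu\rho^{m-2}H_m+(m+1)u\rho^{m-1}H_{m+1}-(m-1)u\rho^{m-1}Y_m\cdot\nabla X. \tag{14}$$
Take the alternating sum of (14) for $m=1,2,3$. The terms in $H_2$ and $H_3$ cancel, and we obtain
$$\nabla u\cdot\nabla X-\operatorname{div}\big(u(\nabla X+V)\big)=u\,W\cdot\nabla X+4u\rho^2H_4, \tag{15}$$
where
$$V=\rho Y_2-\rho^2Y_3,\qquad W=\rho Y_2-2\rho^2Y_3.$$
If $\kappa\le1$, then $|V|+|W|\le C\kappa^2/\rho$. So the right side of (15) consists of a quadratic term multiplied by $\nabla X$, and a quartic term. This is the source of the exponent $4$.

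### 3.2. Flatness of the Green function

From now on $u$ is the Green function of $\Omega$. We extend it to $\mathbb R^{d+1}$ as the fundamental solution centred at the pole minus the Newtonian potential of $\omega$. Away from the pole, $u$ is nonnegative and subharmonic, with $\Delta u=\omega$. It vanishes off $\overline\Omega$. All balls below are small enough to avoid the pole.

For $\xi\in\partial\Omega$ put
$$M(\xi,r)=\sup_{B(\xi,r)}u,\qquad\beta(\xi,r)=\frac1{M(\xi,r)}\min_{v\in\mathbb R^{d+1}}\ \sup_{x\in B(\xi,r)}\big|u(x)-(v\cdot(x-\xi))^+\big| .$$

**Lemma 7.** If $\theta(\xi,\cdot)$ satisfies (D) or (L), then $\beta(\xi,r)\to0$, and $\beta(\xi,\cdot)$ satisfies the same condition near $r=0$.

*Proof.* We omit $\xi$ from the notation. Consider one scale $r$, and suppose $\theta(r)\le\tau\le c$, where $c=c(d)$ is small. Normalize so that $\xi=0$, $r=1$ and $M(1)=1$. Write $\theta,\beta,e$ for the quantities at this scale, and put $t=x\cdot e$.

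Since $u=0$ where $t<-\theta$, comparison with a harmonic function in a half-ball gives $u\le C(t+\theta)^+$ in $B(0,\frac34)$. Let $B^+=B(\theta e,\frac12)\cap\{t>\theta\}\subset\Omega$. Let $w$ be the bounded harmonic function in $B^+$ that equals $u$ on the curved boundary and $0$ on the flat boundary. Then $0\le u-w\le C\theta$ in $B^+$.

Let $m=\partial_ew(\theta e)\in[0,C]$. Odd reflection and interior estimates give, for every real $m_0$,
$$|w-m(t-\theta)|\le C\tau^2\sup_{B^+\cap B(\theta e,1/4)}|w-m_0(t-\theta)|\qquad\text{in }B^+\cap B(0,\tau).$$
We bound the supremum in two ways.

* For $m_0=0$ it is at most $Cm$, by the Poisson formula for the reflected function and $w\ge0$.
* Let $v$ attain the minimum defining $\beta$. Then $|v|\le2$, and $v\cdot x\le\beta$ on $B(0,1)\cap\{t<-\theta\}$. So $|v-m_0e|\le C(\beta+\theta)$ for $m_0=(v\cdot e)^+$. With this $m_0$, the supremum is at most $C(\beta+\theta)$.

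Consequently,
$$|u-mt^+|\le C\tau^2\min(m,\beta)+C\theta\quad\text{in }B(0,\tau).$$
In particular $m\tau\le2M(\tau)+C\theta$. Undoing the normalization, we get
$$\beta(\tau r)\le C\tau+C\theta(r)\frac{M(r)}{M(\tau r)},\qquad\beta(\tau r)\le C\big(\tau^2\beta(r)+\theta(r)\big)\frac{M(r)}{M(\tau r)}. \tag{16}$$

Since $\theta(r)\to0$, we have $e(r)-e(r/2)\to0$. Harnack's inequality along the points $\xi+\frac r2e(r)$ gives $M(r)\ge c_\xi r^q$, with $q=q(d)$. So for each $\tau$ there are arbitrarily small $r$ with $M(\tau r)\ge\tau^{q+1}M(r)$. The first inequality in (16) then yields $\liminf_{r\to0}\beta(r)=0$.

Now fix a small $\tau=\tau(d)$. If $\beta(r)\le\tau/4$, the definition of $\beta$ gives $M(\tau r)\ge\tau M(r)/2$. For small $r$, the second inequality in (16) then gives
$$\beta(\tau r)\le\tfrac12\beta(r)+C\theta(r).$$
We also have $\beta(s)\le2\tau^{-1}\beta(r)$ for $\tau r\le s\le r$.

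Start at a sufficiently small $r$ with $\beta(r)\le\tau/4$. This bound persists at all the scales $\tau^nr$, and
$$\beta(\tau^nr)\le2^{-n}+C\sum_{0\le i<n}2^{i-n}\theta(\tau^ir).$$
Convolution with a geometric sequence preserves both $\ell^4$ and the bound $O(n^{-1/4})$. Since $r\theta(r)$ is nondecreasing, (D) implies $\sum_i\theta(\tau^ir)^4<\infty$. The lemma follows. ∎

### 3.3. A sawtooth region

Suppose that the density assertion of Theorem 2 fails. Then $\Theta(\xi,r)=r^{-d}\omega(B(\xi,r))$ tends to $\infty$, or tends to $0$, on a subset of $\mathcal G$ of positive harmonic measure.

The functions $\theta,\beta,\Theta$ are Borel in $\xi$ and left-continuous in $r$. Apply Lemma 7, Egorov's theorem and the Besicovitch density theorem. They give compact sets $F\subset F_0\subset\partial\Omega$ with $\omega(F)>0$, and $r_1>0$, with the following properties.

* Uniformly on $F_0$, we have $\theta\to0$, $\beta\to0$, and either $\Theta\to\infty$ or $\Theta\to0$.
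* $\omega(F_0\cap B(\xi,r))\ge\frac12\omega(B(\xi,r))$ for $\xi\in F$ and $r\le r_1$.
* Either $\int_0^{r_1}\beta(\xi,r)^4\,dr/r\le C$ on $F_0$ (*Case D*), or $\beta(\xi,r)\le C(\log\frac1r)^{-1/4}$ for $\xi\in F_0$ and $r\le r_1$ (*Case L*).

From now on, constants may depend on these data.

Apply the definition of $\beta$ in balls whose radius is a large fixed multiple of $r$. It shows that as $r\to0$,
$$\frac{u(\xi+rz)}{M(\xi,r)}-(z\cdot e(\xi,r))^+\to0, \tag{17}$$
uniformly for $\xi\in F_0$ and locally uniformly in $z\in\mathbb R^{d+1}$. Hence $M(\xi,2r)/M(\xi,r)\to2$ and $\log M(\xi,r)\sim\log r$, uniformly on $F_0$. Taking Laplacians in (17), we get for small $r$
$$\omega(B(\zeta,s))\approx r^{d-1}M(\xi,r)\qquad\big(\zeta\in\partial\Omega\cap B(\xi,2r),\ \ r/4\le s\le4r\big). \tag{18}$$
Here we used that $\zeta$ lies within $o(r)$ of the plane $\xi+e(\xi,r)^\perp$.

Put $D(x)=\operatorname{dist}(x,F)$ and $\delta(x)=\operatorname{dist}(x,\Omega^c)$. For a small $r_2\le r_1/8$, let
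$$S=\{x\in\Omega:\ D(x)\le4\delta(x),\ D(x)\le r_2\}.$$
For $x\in S$, write $r=D(x)$ and let $\xi\in F$ be a nearest point.

Let $\zeta\in F_0\cap B(\xi,r)$ and $4r\le s\le8r$. The ball $B(x,r/4)$ lies in $\Omega\cap B(\zeta,s)$. By flatness and (17), the linear function in the definition of $\beta(\zeta,s)$ is positive on $B(x,r/8)$. Interior estimates on that ball give
$$u(x)\approx M(\xi,r),\qquad|\nabla u(x)|\approx\Theta(\xi,r),\qquad\rho(x)\approx r,\qquad\kappa(x)\le C\beta(\zeta,s). \tag{19}$$

In particular, within $S$ we have $u\to0$ if and only if $D\to0$, and then $|X|\to\infty$ uniformly. After decreasing $r_2$, we may assume that $|X|\ge1$, $\kappa\le1$ and $u<1/e$ on $S$. Put
$$h=(\log\tfrac1u)^{-1/4}.$$
Then $h\approx(\log\frac1D)^{-1/4}$ on $S$. In Case L this gives $\kappa\le Ch$.

Let $\chi(s)=\min(1,(s-1)^+)$. On $\Omega$, define the locally Lipschitz cutoff
$$\eta=\chi(4\delta/D)\,\big(1-\chi(2D/r_2)\big).$$
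It vanishes off $S$.

**Lemma 8.**

1. $\int_Su\rho^{-2}h^5\,dx<\infty$. In Case D, also $\int_Su\rho^{-2}\kappa^4\,dx<\infty$.
2. $\int_S|\nabla\eta||\nabla u|\,dx<\infty$.
3. For some $c_0>0$ and all small $t>0$, $\ t^{-1}\int_{\{t<u<2t\}}\eta|\nabla u|^2\,dx\ge c_0$.

*Proof.* (1) By (19), $u\rho^{-2}=|\nabla u|/\rho\le Cr^{-d-1}\omega(F_0\cap B(\xi,r))$. Hence
$$(u\rho^{-2}\kappa^4)(x)\le C\int_{F_0}\int_0^{r_1}\frac{\mathbf 1_{\{|x-\zeta|<s\}}}{s^{d+1}}\,\beta(\zeta,s)^4\,\frac{ds}s\,d\omega(\zeta).$$
Integrating in $x$ proves the assertion in Case D. The same bound holds with $h^5$ in place of $\kappa^4$ and $(\log\frac1s)^{-5/4}$ in place of $\beta^4$, which proves the other assertion.

(2) The set $S\cap\{D\ge r_2/2\}$ is compact in $\Omega$ and contributes a finite amount. On the rest of $S$, we have $\nabla\eta=0$ unless $\delta(x)\le r/2$, and in that case $|\nabla\eta|\le C/r$.

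For such $x$, let $\hat x\in\partial\Omega$ be a nearest point. Every $\zeta\in B(\hat x,r/4)$ satisfies $r/4\le D(\zeta)\le2r$ and $|x-\zeta|\le3D(\zeta)$. By (18) and (19),
$$|\nabla\eta(x)||\nabla u(x)|\le C\frac{\omega(B(\hat x,r/4))}{r^{d+1}}\le C\int_{\partial\Omega\setminus F}\frac{\mathbf 1_{\{|x-\zeta|\le3D(\zeta)\}}}{D(\zeta)^{d+1}}\,d\omega(\zeta).$$
The integral in $x$ of the right side is at most $C$.

(3) Let $\zeta\in F$ and let $t$ be small. Choose $s$ with $4t\le M(\zeta,s)\le12t$. By (17), the set
$$A_t(\zeta)=\{x:\ t<u(x)<2t,\ \eta(x)=1,\ |x-\zeta|\le2\delta(x)\}$$
contains the ball of radius $s/100$ centred at $\zeta+\frac{3ts}{2M(\zeta,s)}e(\zeta,s)$. So $\int_{A_t(\zeta)}\delta^{-d-1}\,dx\ge c$. Integrate over $F$, and use Fubini's theorem, (18) and (19):
$$c\,\omega(F)\le\int_{\{t<u<2t\}}\eta\,\frac{\omega(\overline B(x,2\delta(x)))}{\delta(x)^{d+1}}\,dx\le C\int_{\{t<u<2t\}}\eta\,\frac{|\nabla u|}\rho\,dx.$$
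Since $|\nabla u|/\rho=|\nabla u|^2/u$, this proves (3). ∎

### 3.4. Vector fields with almost nonnegative divergence

**Lemma 9.** There are a constant $C$ and a nonnegative $f\in L^1(S)$ with the following property. For each $\alpha\in(0,1)$, some vector field $P_\alpha$, smooth near $S$, satisfies on $S$
$$\big|P_\alpha-(1-|X|^{-\alpha})\nabla u\big|\le C\alpha|\nabla u|,\qquad\operatorname{div}P_\alpha\ge-\alpha f. \tag{20}$$

*Proof.* Let $\phi_\alpha(X)=1-|X|^{-\alpha}$. For $|X|\ge1$ we have $\phi_\alpha''<0$ and
$$|\phi_\alpha'|+|\phi_\alpha''|+(\phi_\alpha')^2/|\phi_\alpha''|\le C\alpha .$$

*Case D.* Put
$$P_\alpha=\phi_\alpha\nabla u-u\phi_\alpha'\,(\nabla X+V).$$
The first bound in (20) holds because $u|\nabla X+V|\le C\kappa|\nabla u|$. By (15),
$$u^{-1}\operatorname{div}P_\alpha=|\phi_\alpha''|\big(|\nabla X|^2+V\cdot\nabla X\big)+\phi_\alpha'\big(W\cdot\nabla X+4\rho^2H_4\big).$$
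Completing the square in $\nabla X$ shows that the right side is at least $-C\alpha\kappa^4\rho^{-2}$. Take $f=Cu\rho^{-2}\kappa^4$, which is integrable by Lemma 8.

*Case L.* For a smooth function $\phi(X,h)$ put
$$P[\phi]=\phi\nabla u-u\phi_X(\nabla X+V)+\tfrac12u\rho\,\phi_{XX}Y_2 .$$
We have $\nabla h=\frac14h^5\nu/\rho$. Using (15), then (14) with $m=2$, and then (13), we find
$$\begin{aligned}\frac{\rho^2}u\operatorname{div}P[\phi]\ \ge\ &\tfrac14h^5\phi_h-\tfrac12\kappa^2\phi_{XX}\\&-C\kappa^3\big(|\phi_X|+|\phi_{XX}|+|\phi_{XXX}|\big)-Ch^5\big(|\phi_{Xh}|+|\phi_{XXh}|\big).\end{aligned} \tag{21}$$
Write $y=h|X|$, and recall that $\kappa\le Ch$.

For $\phi=\phi_\alpha$, the right side of (21) is at least
$$\alpha|X|^{-\alpha-2}\kappa^2\big(\tfrac12-C\kappa|X|\big).$$
This is nonnegative when $y$ is below a fixed positive constant, and it is always at least $-C\alpha h^4/y$. Thus
$$\frac{\rho^2}u\operatorname{div}P[\phi_\alpha]\ge-C\alpha\,\frac{h^4y}{(1+y)^2}. \tag{22}$$

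Next take $\phi=\Phi(h|X|)$, where $\Phi(y)=1-\exp(-\Lambda y/(1+y))$ and $\Lambda>0$ is to be chosen. Then
$$\Phi'\ge\Lambda e^{-\Lambda}(1+y)^{-2},\qquad-\Phi''\ge\Lambda(1+y)^{-2}\Phi',$$
and $(1+y)|\Phi^{(i)}|\le C_\Lambda$ for $i=1,2,3$. So the right side of (21) is at least
$$\Phi'(y)\Big[\tfrac14h^4y+\kappa^2h^2\Big(\frac\Lambda{2(1+y)^2}-C_1\Big)\Big]-C_\Lambda h^5,$$
where $C_1$ does not depend on $\Lambda$.

Since $\kappa\le Ch$, we can choose $y_1$ so that $C_1\kappa^2h^2\le\frac18h^4y$ whenever $y\ge y_1$. Then take $\Lambda=2C_1(1+y_1)^2$. The bracket is now at least $\frac18h^4y$ for every $y$. Hence
$$\frac{\rho^2}u\operatorname{div}P[\Phi(h|X|)]\ge c\,\frac{h^4y}{(1+y)^2}-Ch^5. \tag{23}$$

Put $P_\alpha=P[\phi_\alpha]+C_2\alpha\,P[\Phi(h|X|)]$ with $C_2$ large. By (22) and (23), the second bound in (20) holds with $f=Cu\rho^{-2}h^5$, which is integrable by Lemma 8. The first bound holds because $\Phi,\Phi',\Phi''$ are bounded and $u|\nabla X+V|+u\rho|Y_2|\le C|\nabla u|$. ∎

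### 3.5. Conclusion

For $t>0$, the vector field $\eta\,\chi(u/t)P_\alpha$ is Lipschitz with compact support in $\Omega$. Its divergence therefore has integral zero. By (20),
$$\begin{aligned}\frac1t\int_{\{t<u<2t\}}\eta\,\nabla u\cdot P_\alpha&=-\int_S\chi(u/t)\big(\eta\operatorname{div}P_\alpha+\nabla\eta\cdot P_\alpha\big)\\&\le\alpha\|f\|_{L^1(S)}+\int_S|\nabla\eta||\nabla u|\,\big(1-|X|^{-\alpha}+C\alpha\big).\end{aligned}$$

Fix a small $\alpha$ and let $t\to0$. Then $|X|\to\infty$ uniformly on $S\cap\{u<2t\}$. By (20) and Lemma 8(3), the left side is eventually at least $c_0/2$.

The last line does not depend on $t$. It tends to $0$ as $\alpha\to0$, by Lemma 8(2) and dominated convergence. This contradiction proves the density assertion.

Finally, suppose $\mathcal H^d(\partial\Omega)<\infty$. Let $\xi\in\mathcal G$ and let $r$ be small. Every line parallel to $e(\xi,r)$ that passes within $r/2$ of $\xi$ meets $\partial\Omega\cap B(\xi,r)$. Hence $\sigma(B(\xi,r))\ge cr^d$.

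Let $A\subset\mathcal G$ be a Borel set with $\sigma(A)=0$. The Besicovitch differentiation theorem gives $\sigma(B(\xi,r))/\omega(B(\xi,r))\to0$ for $\omega$-almost every $\xi\in A$. At those points $r^{-d}\omega(B(\xi,r))\to\infty$. By the density assertion, $\omega(A)=0$. ∎

## References

[Ak] M. Akman, On the absolute continuity of $p$-harmonic measure and surface measure in Reifenberg flat domains, *Pacific J. Math.* 286 (2017).

[AAM] M. Akman, J. Azzam, M. Mourgoglou, Absolute continuity of harmonic measure for domains with lower regular boundaries, arXiv:1605.07291.

[Az] J. Azzam, Sets of absolute continuity for harmonic measure in NTA domains, arXiv:1410.2782.

[AMT] J. Azzam, M. Mourgoglou, X. Tolsa, Singular sets for harmonic measure on locally flat domains with locally finite surface measure, *Int. Math. Res. Not.* (2017); arXiv:1501.07585.

[B] M. Badger, Null sets of harmonic measure on NTA domains: Lipschitz approximation revisited, *Math. Z.* 270 (2012); arXiv:1003.4547.

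[BJ] M. Badger, R. Jain, Universal dimension drop for harmonic measure, arXiv:2612.15393.

[DJ] G. David, D. Jerison, Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals, *Indiana Univ. Math. J.* 39 (1990).

[DT] G. David, T. Toro, Reifenberg parameterizations for sets with holes, *Mem. Amer. Math. Soc.* 215 (2012).

[JW] P. Jones, T. Wolff, Hausdorff dimension of harmonic measures in the plane, *Acta Math.* 161 (1988).

[KT] C. Kenig, T. Toro, Harmonic measure on locally flat domains, *Duke Math. J.* 87 (1997).

[LVV] J. Lewis, G. Verchota, A. Vogel, Wolff snowflakes, *Pacific J. Math.* 218 (2005).

[LT] L. Lloret, X. Tolsa, Failure of almost monotonicity of harmonic measure density ratios at points of vanishing codimension-one density, arXiv:2608.17838.

[R] R. Reilly, Variational properties of functions of the mean curvatures for hypersurfaces in space forms, *J. Differential Geom.* 8 (1973).

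[S] S. Semmes, Analysis vs. geometry on a class of rectifiable hypersurfaces in $\mathbb R^n$, *Indiana Univ. Math. J.* 39 (1990).

[T] T. Toro, Geometric conditions and existence of bi-Lipschitz parameterizations, *Duke Math. J.* 77 (1995).

[W] T. Wolff, Counterexamples with harmonic gradients in $\mathbb R^3$, in *Essays on Fourier Analysis in Honor of Elias M. Stein*, Princeton Univ. Press, 1995.
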